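\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\oB}{\overline B}
\newcommand{\pt}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\Lip}{Lip}

\title{Lipschitz quotient maps of $\R^n$ need not be discrete}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Every Lipschitz quotient map of the plane onto itself has finite fibres. Bates, Johnson, Lindenstrauss, Preiss and Schechtman asked whether this remains true for maps of $\R^n$ onto itself when $n\ge3$. We show that it fails for every $n\ge 3$.

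In fact we determine which sets can be collapsed to a point: a set is contained in a fibre of a Lipschitz quotient $\R^n\to\R^n$ if and only if its complement satisfies a John condition at infinity. Thus a fibre can contain a hyperplane, and its Hausdorff dimension can be arbitrarily close to $n$.

We also construct a Lipschitz quotient which is the identity outside a ball, reverses orientation on an open set, and has infinite fibres.
\end{abstract}

\section{Introduction}

Throughout this paper $n\ge3$, and $B(x,t)$ and $\oB(x,t)$ denote open and closed Euclidean balls. A map $f:\R^n\to\R^m$ is a \emph{Lipschitz quotient} if there is an $L$ such that
\begin{equation}\label{LQ}
\oB(f(x),t/L)\subset f(\oB(x,t))\subset \oB(f(x),Lt)\qquad\text{for all }x\in\R^n,\ t>0 .
\end{equation}
The sets $f^{-1}(y)$ are the \emph{fibres} of $f$. The map is \emph{discrete} if all its fibres are discrete.

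Linear surjections and bi-Lipschitz homeomorphisms satisfy \eqref{LQ}. So does the winding map, which doubles the angle around an $(n-2)$-plane. More generally, so do the maps of bounded length distortion (BLD) of Martio and V\"ais\"al\"a \cite{MV}, and Luisto \cite{Lu} showed that the BLD maps of $\R^n$ are exactly its discrete Lipschitz quotients. On the other hand, a fold along a hyperplane preserves lengths, but violates \eqref{LQ} on the crease.

Condition \eqref{LQ} appears in Gromov's book \cite{Gr}. Its systematic study was begun by Bates, Johnson, Lindenstrauss, Preiss and Schechtman \cite{BJLPS}, who proved that Lipschitz quotients $\R^2\to\R^2$ have finite fibres. By \cite{JLPS}, such a map is a homeomorphism followed by a complex polynomial. When the dimension drops, the fibres can be unexpectedly large: Cs\"ornyei \cite{Cs} constructed a Lipschitz quotient $\R^3\to\R^2$ which is constant on a plane.

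Whether Lipschitz quotients $\R^n\to\R^n$ have finite, or at least discrete, fibres for $n\geq3$ is a question going back to \cite{BJLPS}; see also \cite[Chapter 11]{BL} and \cite{Lu}. To our knowledge it has remained open. We answer it in the negative, and we describe all sets on which such a map can be constant.

\begin{definition}\label{john}
A non-empty set $A\subset\R^n$ has \emph{John complement} if there is a $c>0$ such that for every $x\in\R^n$ there is a $1$-Lipschitz curve $\gamma:[0,\infty)\to\R^n$ with $\gamma(0)=x$ and $\dist(\gamma(t),A)\ge ct$ for all $t$.
\end{definition}

Our construction shares the general idea of iterated zigzags with the method by which Buczolich, Hanson, Maga and V\'ertesy \cite{BHMV} obtained functions with $\Lip f=\mathbf 1_E$. They insert finer and finer zigzags under a fixed bound on the slope, and freeze the function on an increasing sequence of closed sets. Since $\Lip f$ is an upper limit, each point needs a witness only at some arbitrarily small scales, and the later zigzags are arranged not to destroy the earlier witnesses. The left inclusion in \eqref{LQ} can also be tested at some arbitrarily small scales (Lemma \ref{global}). In this analogy, our zigzags are folded balls, and our witnesses are sheets which cover the creases.

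The new difficulty is that every folded ball has a crease of its own. We cover this crease with pieces of other folded balls, which we bring close by pushing branch sets along disjoint arcs. This is where $n\ge3$ is used. The extra room in these dimensions also underlies the light open maps of Wilson \cite{Wi} and Walsh \cite{Wa}, which come with no metric estimates.

In Section \ref{nec} we give the easy proof that fibres have John complement. In Section \ref{cover} we show how to cover all the creases of a map simultaneously (Proposition \ref{link}). In Section \ref{iter} we iterate this to obtain a building block (Theorem \ref{block}). Our main result, Theorem \ref{main} in Section \ref{secmain}, states that every set with John complement lies in a fibre. Finally, Section \ref{compact} contains an example which is the identity outside a ball.

To summarize, for $1\le m\le n$ and $n\geq 3$ we prove that
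$$\text{some Lipschitz quotient $\R^n\to\R^m$ is constant on $A$}\iff\text{$A$ has John complement.}$$
The case where $n=3$, $m=2$ and $A$ is a plane is the existence statement of \cite{Cs} quoted above.

\section{Preliminary definitions and results}

For an open set $\Omega$ we write $\delta(x)=\dist(x,\partial\Omega)$. We will use the following gluing principle, which is checked along segments. Let $f$ be continuous on an open set $V$ and locally $L$-Lipschitz on an open subset $V'$. If $f$ agrees on $V\setminus V'$ with a locally $L$-Lipschitz map of $V$, then $f$ is locally $L$-Lipschitz on $V$.

\begin{definition}
A map $f$ is \emph{$C$-covering at $x$} if $\oB(f(x),t)\subset f(\oB(x,Ct))$ for some arbitrarily small values of $t>0$.
\end{definition}

The next lemma is a standard argument of Ekeland type.

\begin{lemma}\label{global}
A Lipschitz map $f:\R^n\to\R^n$ which is $C$-covering at every point is a Lipschitz quotient.
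\end{lemma}

\begin{proof}
Fix $x_0$ and $y$. Let $x$ minimize $|f(x)-y|$ on the non-empty compact set
$$\{x:|x-x_0|+C|f(x)-y|\le C|f(x_0)-y|\}.$$
If $f(x)\neq y$, we can move $f(x)$ a small distance $t$ towards $y$ by moving $x$ at most $Ct$. The new point lies in the same set, which is a contradiction. Hence $f(x)=y$ and $|x-x_0|\le C|f(x_0)-y|$.
\end{proof}

\begin{definition}
A locally Lipschitz map $g:\Omega\to\R^n$ is \emph{$L$-tame} if $|v|/L\le|Dg(x)v|\le L|v|$ for almost every $x$ and all $v$. A \emph{sheet} of $g$ over an open set $V\subset\R^n$ is a continuous map $s:V\to\Omega$ with $g\circ s=\mathrm{id}$. We use the same word for its image.
\end{definition}

If the Jacobian of an $L$-tame map $g$ is a.e.\ positive, or a.e.\ negative, then $g$ is BLD. By \cite{MV} we then have
\begin{equation}\label{MV}
B(g(x),t/L)\subset g(B(x,t))\quad\text{whenever }B(x,t)\subset\Omega .
\end{equation}
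In particular $g$ is $L$-covering at every point.

Sheets are open embeddings, by invariance of domain. Two sheets over a connected set are equal or have disjoint images. By \eqref{MV}, the sheets of an $L$-tame map are locally $L$-Lipschitz.

If there is a sheet through $x$ over $B(g(x),t)$, we denote its image by $U(x,t)$. It satisfies
$$B(x,t/L)\subset U(x,t)\subset B(x,Lt).$$
The \emph{width} $w(x)$ is the supremum of these $t$, or $0$ if there are none. Thus $w\le L\delta$. If $g$ is a local homeomorphism, then $w\ge\delta/L$ by path lifting. The width of a path is the infimum of $w$ along it.

We need two lemmas about moving paths.

\begin{lemma}\label{detour}
Let $\alpha$ be a rectifiable path in $\R^n$. For $k=1,2$ let $\gamma_k$ be a lift of $\alpha$ under a tame map $g_k$, of width at least $100d$. Let $P_k$ be a set of points such that the sets $U(x,20d)$, $x\in P_k$, exist and are pairwise disjoint. Suppose that no $U(x,6d)$, $x\in P_k$, contains an endpoint of $\gamma_k$.

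Then $\alpha$ can be replaced by a path which is at most twice as long, whose lifts have the same endpoints, stay within $10d$ of $\gamma_k$ (measured in the sheets), and miss all $U(x,d)$, $x\in P_k$.
\end{lemma}

\begin{proof}
The pairs $(a,b)$ of points of positive width with $g_1(a)=g_2(b)$ form a manifold which is locally isometric to $\R^n$, and $(\gamma_1,\gamma_2)$ is a path in it. Within distance $40d$ of this path, mark the pairs with $a\in P_1$ (first kind) and those with $b\in P_2$ (second kind). Marked points of the same kind are at least $20d$ apart.

Put a closed ball of radius $d$ around each marked point. Whenever two marked points of different kinds are within $3d$, replace their two balls by the ball of radius $5d$ around the first. The resulting balls are pairwise disjoint and miss the endpoints. Going along the path, replace the part between the first entry into a ball and the last exit from it by a shortest arc on its boundary.
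\end{proof}

\begin{lemma}\label{generic}
For every $m$ there is an $\varepsilon>0$ with the following property. Let $v_0\dots v_k$ be a polygonal path in $\oB(0,m)$ with $5\le k\le m$. Suppose that its first and last edges have length at least $1$ and distance at least $1$ from each other. Let at most $m$ further segments be given. Then $v_2,\dots,v_{k-2}$ can be moved by less than $1$ so that:
\begin{enumerate}[(i)]
\item the lengths of the edges, the angles between adjacent edges, and the distances between non-adjacent edges are at least $\varepsilon$;
\item the part of $v_1\dots v_{k-1}$ outside $B(v_1,1)\cup B(v_{k-1},1)$ has distance at least $\varepsilon$ from the given segments.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the segments lie in $\oB(0,m+2)$. Since $n\ge3$, for fixed data almost every choice makes all these quantities positive. The same choice works for all nearby data, with half the constant. The set of all data is compact.
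\end{proof}

\section{A necessary condition}\label{nec}

\begin{theorem}\label{necessary}
If a Lipschitz quotient $f:\R^n\to\R^m$ is constant on $A\ne\emptyset$, then $A$ has John complement.
\end{theorem}

\begin{proof}
Assume that $f=0$ on $A$. Given $x$, choose a unit vector $v$ with $f(x)=|f(x)|v$. For $\varepsilon>0$, use \eqref{LQ} to find points $x=x_0,x_1,\dots$ with $|x_{k+1}-x_k|\le\varepsilon$ and $f(x_{k+1})=f(x_k)+\varepsilon v/L$. As $\varepsilon\to0$, a subsequence of the corresponding polygonal paths converges to a $1$-Lipschitz curve $\gamma$ with $f(\gamma(t))=f(x)+tv/L$. Hence $\dist(\gamma(t),A)\ge|f(\gamma(t))|/L\ge t/L^2$.
\end{proof}

\begin{remark}\label{examples}
A set with John complement is uniformly porous, so its Hausdorff dimension is less than $n$. A hyperplane has John complement.

So does $A=C\times C\times\R^{n-2}$, where $C$ is a central Cantor set of constant ratio less than $1/2$. Indeed, there is a $c>0$ such that within $2^k$ of any real number there is a number at distance at least $c2^k$ from $C$. During the time interval $[2^{k+1},2^{k+2}]$, $k\in\mathbb Z$, move the first coordinate (for even $k$) or the second (for odd $k$) to such a number, chosen for its initial value. Meanwhile the other coordinate has distance at least $c2^{k-1}$ from $C$. The dimension of these sets $A$ can be arbitrarily close to $n$.
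\end{remark}

\section{Covering the creases}\label{cover}

Let $\bar x$ be the reflection of $x$ in the hyperplane $\{x_n=0\}$. Put
$$\varphi(x)=\bar x\quad(|x|\le1),\qquad\varphi(x)=\bar x/|x|^2\quad(|x|\ge1).$$

\begin{definition}
A \emph{fold} of $g$ with centre $y$ and radius $r$ is an embedding $\psi:B(0,3)\to\Omega$ with $g\circ\psi=y+r\varphi$. Its \emph{negative ball} is $\psi(\oB(0,1))$, its \emph{crease} is the sphere $\partial B(y,r)$, and its \emph{outer sheet} is $\psi(\{1<|x|<3\})$. The \emph{depth} of a point $z$, and of the point of the outer sheet over $z$, is $r-|z-y|$.
\end{definition}

The following maps take the place of zigzags.

\begin{lemma}\label{bouquet}
For every $M\in\mathbb N$ and $0<\eta<1/100$ there are disjoint closed balls $\oB(p_j,a)\subset B(0,\eta)$, $1\le j\le M$, and a tame map $\Phi:\R^n\to\R^n$, equal to the identity outside these balls, with the following properties.
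\begin{enumerate}[(i)]
\item $\Phi$ has folds $x\mapsto p_j+a_jx$ inside $B(p_j,a)$, with centres $p_j$ and radii $r_j$. Their creases are disjoint and lie in $\{1<|y|<1.1\}$. The Jacobian is positive a.e.\ outside their negative balls, and $\Phi(B(0,\eta))\subset B(0,1.1)$.
\item Let $\Delta_j$ be the disc $\oB(p_j,a)\cap(p_j+\{x_n=0\})$. The outer sheet of the $j$-th fold extends to a sheet $s_j$ over $B(p_j,r_j)\setminus\Delta_j$, with image in $B(p_j,a)$.
\item Near $\Delta_j$ there is a second sheet, equal to the identity outside $B(p_j,a)$. Together with $s_j$ it forms a proper two-fold cover of a neighbourhood of $\Delta_j$, branched over the rim of $\Delta_j$. The two sheets are interchanged on crossing $\Delta_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Use polar coordinates around an $(n-2)$-plane. Choose a smooth circle map of degree $2$ with positive derivative, which is $\theta\mapsto\theta$ for $|\theta|\le\pi/2$ and $\theta\mapsto\theta+\pi$ near $\theta=\pi$. Apply it to the angle. Now conjugate by a M\"obius map which takes $\{|\theta|>\pi/2\}$ to $B(0,1)$ and $\{\theta=\pi\}$ to the equatorial disc in $\{x_n=0\}$.

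We obtain a two-fold branched cover $\omega$ of $\R^n\cup\{\infty\}$. It is the identity outside $B(0,1)$ and equals $\bar x/|x|^2$ near $0$. Over the complement of the disc it has two sheets, which are interchanged across the disc. For large $t$ let $\omega_t(x)=t^2\bar x$ on $B(0,1/t)$, and $\omega_t=\omega$ elsewhere. Then $\omega_t$ is tame and $\omega_t(x/t)=t\varphi(x)$ for $|x|<3$.

Choose distinct $r_j\in(1,1.1)$, then distinct $p_j$ very close to $0$, and then a small $a$. Put $\Phi(x)=p_j+a\,\omega_{r_j/a}((x-p_j)/a)$ on $B(p_j,a)$.
\end{proof}

For each $j$ we fix two paths in $\oB(0,2\eta)$.
\begin{itemize}
\item The \emph{exit path} leaves the rim of $\Delta_j$ radially, in the hyperplane of $\Delta_j$, and goes to $\partial B(0,2\eta)$ avoiding all the balls $\oB(p_k,a)$. It has one lift in $s_j$ and one in the identity sheet.
\item The \emph{gate path} has both ends on $\partial B(0,2\eta)$, avoids the other balls $\oB(p_k,a)$, and crosses $\Delta_j$ once, at its centre. It has a lift of positive width which starts in the identity sheet and ends in $s_j$.
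\end{itemize}

Next we define a fold whose crease is covered. Write $\pt ab=ae_1+be_n$. Let $T_1$ and $T_2$ be the open $\frac15$-neighbourhoods of the segments $[\pt{-3}2,\pt{-3}6]$ and $[\pt{-3}6,\pt06]$. Put
$$T_3=\{|x|<200,\ x_1>-1\},\qquad T=T_1\cup T_2\cup T_3,\qquad J=B(\pt{-2}6,\tfrac12).$$
Let $Z$ be the union of the polygonal path $\pt{-3}1\pt{-3}6\pt06$ and the half-ball $\{|x|\le150,\ x_1\ge0\}$. Fix a diffeomorphism $\Theta$, compactly supported in $T$, such that
\begin{equation}\label{Theta}
\Theta^{-1}(Z)\subset[\pt{-3}1,\pt{-3}2]\cup B(\pt{-3}2,\tfrac1{10}).
\end{equation}
To obtain $\Theta^{-1}$, contract radially in the convex sets $T_3$, $T_2$, $T_1$, in this order, towards $\pt06$, $\pt{-3}6$, $\pt{-3}2$ respectively.

For small $\lambda>0$ choose a maximal $10\lambda$-separated subset $E_\lambda$ of the unit sphere. For $u\in E_\lambda$ let $\sigma_{u,+}$ be a similarity of ratio $\lambda$ which takes $0$ to $u$ and the direction $e_n$ to $-u$. Let $\sigma_{u,-}$ be $\sigma_{u,+}$ precomposed with the reflection $x_1\mapsto-x_1$. On bounded sets, the depth of $\sigma_{u,\pm}(x)$ below the unit sphere is $\lambda x_n+O(\lambda^2)$. Put
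$$N=\oB\big(0,\tfrac1{1-4\lambda}\big),\qquad\Omega_\lambda=\big\{1<|x|<\tfrac1{1-3\lambda}\big\},$$
and define $G_\lambda:N\to\R^n$ by
$$G_\lambda(x)=\begin{cases}\sigma_{u,\pm}\circ\Theta\circ\sigma_{u,\pm}^{-1}(\varphi(x))&\text{if }|x|>1\text{ and }\varphi(x)\in\sigma_{u,\pm}(T_1),\\ \varphi(x)&\text{otherwise.}\end{cases}$$
The sets $\sigma_{u,\pm}(T_1)$ are disjoint, and in the shell of depth at most $4\lambda$ each is separated from the rest of its $\sigma_{u,\pm}(T)$. So $G_\lambda$ is an orientation-preserving local diffeomorphism for $|x|>1$, and it is tame with a constant independent of $\lambda$. By \eqref{Theta}, $G_\lambda$ has a sheet in $\Omega_\lambda$ over a neighbourhood of each $\sigma_{u,\pm}(Z)$. In particular
\begin{equation}\label{nbhd}
G_\lambda(\Omega_\lambda)\text{ contains the $130\lambda$-neighbourhood of the unit sphere.}
\end{equation}

The next definition describes where copies of $\Phi$ are to be inserted.

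\begin{definition}\label{system}
Let $G:\Omega\to\R^n$ be tame and let $0<\kappa<1$. A \emph{road at scale $\rho$} is a path of length at most $\rho/\kappa$ and width at least $\kappa\rho$. A \emph{$\kappa$-system} for $G$ consists of \emph{sites} $q=(x_q,\rho_q)$, with $y_q=G(x_q)$, and a possibly empty family of folds $\psi_p$ of $G$, with centres $y_p$ and radii $r_p$, such that the following hold.
\begin{enumerate}[(S1)]
\item The sets $U(x_q,\kappa\rho_q)$ and $\psi_p(B(0,3))$ exist and are pairwise disjoint. On them $\delta/\rho_q$, respectively $\delta/r_p$, lies in $[\kappa,1/\kappa]$. The maps $\psi_p/r_p$ are $\kappa^{-1}$-bi-Lipschitz. The Jacobian of $G$ is positive a.e.\ outside the negative balls.
\item If $\rho_q\le|y-y_q|\le1.1\rho_q$, then there is a site $q'$ with
$$\kappa\rho_q\le|y-y_{q'}|\le0.9\rho_{q'},\qquad|y_q-y_{q'}|\ge\kappa\rho_q,$$
and a road at scale $\rho_q$ from $x_q$ to $x_{q'}$ whose image lies in $B(y_q,|y-y_q|-\kappa\rho_q)$.
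\item For each $p$ there is a site $q'$ with $\oB(y_p,r_p)\subset B(y_{q'},0.9\rho_{q'})\setminus B(y_{q'},\kappa r_p)$, such that $x_{q'}$ is joined to each point of depth $r_p/2$ of the outer sheet of $\psi_p$ by a road at scale $r_p$ whose image lies in $B(y_{q'},0.9\rho_{q'})$.
\end{enumerate}
In (S2) and (S3) we call $q'$ the \emph{lender}.
\end{definition}

\begin{proposition}\label{link}
Given $L$ and $\kappa$, there are a map $\Phi$ as in Lemma \ref{bouquet} and a number $\lambda_0>0$ with the following property. Suppose that $G:\Omega\to\R^n$ is $L$-tame and has a $\kappa$-system, and let $\lambda<\lambda_0$. Let $i$ run over the old indices $p$ and the new indices $(q,j)$, $1\le j\le M$. For $i=(q,j)$ put
$$\psi_i(x)=s_q\big(y_q+\rho_q(p_j+a_jx)\big),\qquad y_i=y_q+\rho_qp_j,\qquad r_i=\rho_qr_j,$$
where $s_q$ is the sheet of $G$ through $x_q$. Then there is a tame map $g:\Omega\to\R^n$ such that:
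\begin{enumerate}[(i)]
\item $g\circ\psi_i=y_i+r_iG_\lambda$ on $N$ for every $i$;
\item the Jacobian of $g$ is positive a.e.\ outside the sets $\psi_i(\oB(0,1))$;
\item $|g-G|\le C\delta$ for some $C$, and $g(\Omega)\subset G(\Omega)\cup\bigcup_qB(y_q,1.1\rho_q)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We choose constants $Q,c_0,\eta,R,M,c,\lambda_0$ in this order, depending only on $n,L,\kappa$. A bound is called \emph{uniform} if it depends only on these and on $\lambda$.

By (S1), $\delta$ is comparable to $\rho$ along the roads at scale $\rho$ in (S2) and (S3). All the sets which we associate below with a fold of radius $r$ lie near such a road, in the fold itself, or in the sets $U(x_q,\kappa\rho_q)$ at the ends of the road. So they lie within distance $O(r)$ of the fold, in the region where $\delta$ is comparable to $r$, with constants depending only on $n,L,\kappa$. We can therefore choose $Q$ so that folds and sites which come near each other in this way have sizes in ratio at most $Q$. By comparing volumes, we can also assume that each site is a lender for at most $Q$ sites and old folds.

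\medskip\noindent\emph{Step 1: inserting the folds.}
Let $g_0=y_q+\rho_q\Phi((G-y_q)/\rho_q)$ on $U(x_q,\kappa\rho_q)$, and $g_0=G$ elsewhere. This map is tame, and the $\psi_i$ are folds of it with disjoint images. Each new fold $(q,j)$ comes with a disc $\Delta_{q,j}$ and a sheet $s_{q,j}$, and these sheets are pairwise disjoint. Until Step 6, widths and lifts refer to $g_0$ unless we say otherwise.

\medskip\noindent\emph{Step 2: links.}
Let $y$ be a point on the crease of the fold $i$. Let $q'$ be the lender given by (S2) if $i$ is new, and by (S3) if $i$ is old. Let $1\le j\le M$. We define the \emph{host} to be the fold $i$ if $i$ is new, and the fold $(q',j)$ if $i$ is old. We claim that there is a path $\alpha$, called a \emph{link}, with the following properties.
\begin{enumerate}[(a)]
\item Its length is at most $r_i/c$. It starts on the rim of the host's disc with a radial segment of length $cr_i$ in the hyperplane of that disc. It ends with the last $cr_i$ of the radius $[y_i,y]$.
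\item It has two lifts starting at the same branch point, one of which stays in the host's sheet. Between the two end segments both lifts have width at least $cr_i/2$, and $\alpha$ has distance at least $cr_i/2$ from the host's disc and the host's crease.
\item Over the last segment one lift lies in the outer sheet of $i$ and the other in $s_{q',j}$. The sheet $s_{q',j}$ is defined on $B(y,cr_i)$.
\end{enumerate}

Suppose first that $i$ is a new fold at the site $q$. Let $y^*\in[y_i,y]$ have depth $c_0r_i$, where $c_0$ is so small that $\oB(y,3c_0r_i)\subset B(y_{q'},0.95\rho_{q'})\setminus B(y_{q'},\kappa\rho_q/2)$. Consider the image of the road in (S2), followed by the segment $[y_{q'},y^*]$. Put $d=2Q\eta r_i$, with $\eta$ so small that $1000d$ is less than $c_0r_i$ and $\kappa r_i/Q$. Cut off the two ends of the road, and the beginning of the segment, where they reach distance $6d$ from $y_q$ or $y_{q'}$.

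Apply Lemma \ref{detour} to the shortened road with $g_1=\mathrm{id}$, $P_1=\{y_q\}$, $g_2=G$, and $P_2$ the set of nearby points $x_{q''}$. Apply it to the shortened segment with $g_1=g_2=\mathrm{id}$, $P_1=\{y_q\}$ and $P_2=\{y_{q'}\}$. Both paths now stay away from the disc of $i$, so they lift to the sheet of $i$. The modified road stays away from the set where $g_0\ne G$, and the modified segment lifts to $s_{q',j}$.

Join the rim of the disc of $i$ to the first path by the exit path of $i$. Join the two paths by the gate path of $(q',j)$. In both cases we add arcs of length $O(d)$ in the shell between the radii $2\eta\rho$ and $6d$ around $y_q$ or $y_{q'}$, where $\rho=\rho_q$ or $\rho_{q'}$. The gate path is far from $y_q$, so the first lift remains in the sheet of $i$. Finally append $[y^*,y]$.

If $i$ is old, let $y^*\in[y_i,y]$ have depth $r_i/2$ and use the road of (S3) which ends over $y^*$. Cut off its beginning and apply Lemma \ref{detour} as before, with $P_1=\{y_{q'}\}$. Prepend the exit path of $(q',j)$ and append $[y^*,y]$.

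In both cases (a)--(c) hold with a constant $c$ which depends on $\Phi$ but not on $\lambda$.

\medskip\noindent\emph{Step 3: reserving sheets.}
A \emph{task} is a triple $\tau=(i,u,\pm)$ with $u\in E_\lambda$. Its \emph{unit} is $\ell=\lambda r_i$. When working with $\tau$ we use the coordinates $x\mapsto y_i+r_i\sigma_{u,\pm}(x)$ in the target, so that $T$ and $J$ denote the corresponding copies of these sets. Let $q'$ be the lender for the point $y=y_i+r_iu$, and put $R=10^6Q^2$.

We choose $j=j(\tau)$ so that the \emph{reserves} $s_{q',j}(B(y,R\ell))$ of different tasks are disjoint. Two reserves can meet only if they have the same $q'$ and $j$ and the two balls meet. The tasks with lender $q'$ come from at most $Q$ sites and old folds. The creases at one site are disjoint, so for small $\lambda$ only one of them contributes a ball meeting $B(y,R\ell)$. Each crease contributes a number of such balls bounded in terms of $n,Q,R$. Thus every task conflicts with at most $M_0(n,Q,R)$ others. We take $M=M_0+1$ and choose the $j(\tau)$ greedily. We give $\tau$ the link belonging to $i$, $y$ and $j(\tau)$.

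\medskip\noindent\emph{Step 4: clearing the way.}
A fold is the host of a uniformly bounded number of tasks. Since $n\ge3$, we can give them distinct starting points on the rim, each within $\ell$ of the start of its link, whose mutual distances are at least a uniform multiple of $\ell$. Let $I_\tau$ be the outward radial segment of length $\ell$ from the starting point of $\tau$. Let $I'_\tau=[\pt{-2}{250},\pt{-2}6]$ and
$$Y=\{x:x_1\le-1,\ x_1^2+\dots+x_{n-1}^2\le16,\ 1\le x_n\le R\}.$$
For small $\lambda$, the sets $\sigma_{u,\pm}(Y)$ are at least $\lambda$ apart. The \emph{protected set} $\mathcal P_\tau$ is the union of three sets:
\begin{itemize}
\item the two lifts of $I_\tau$;
\item the part of the outer sheet of $i$ over $Y\cap\{x_n\le300\}$;
\item the \emph{obstacle} $s_{q',j}(\oB(y,300\ell))$.
\end{itemize}
Points of the first two sets have width at most $301\ell$. By (c), points of the obstacle have width at least $cr_i/2$. For small $\lambda$, different protected sets are therefore uniformly separated, relative to their units.

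Take the part of the link from the point at distance $R\ell/2$ from the rim to the point $\pt0{R/2}$. Both its lifts have width at least $R\ell/3$. Apply Lemma \ref{detour} to it, with $d=600Q\ell$ and with $P_1=P_2$ the set of centres of the nearby obstacles. The hypotheses hold because the reserves are disjoint, and because at each endpoint a lift is either close to a rim or a crease, or lies in the reserve of $\tau$ at distance $R\ell/2$ from its centre. The new lifts keep a definite distance from all obstacles. Their width is at least $R\ell/4$, so they also keep away from the other two parts of all protected sets and from all the sets $\psi_{i'}(N)$.

Prolong $I_\tau$ radially to length $R\ell/2$, and prolong $I'_\tau$ to $\pt{-2}{R/2}$. Join them to the new path by segments of length at most $3\ell$. One lift of the prolonged $I'_\tau$ lies in the outer sheet over $Y$, and the other lies in the reserve of $\tau$.

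We have obtained a path $\alpha_\tau$ which begins with $I_\tau$ and ends with $I_\tau'$. For a uniform $\sigma>0$ it has the following properties.
\begin{itemize}
\item Its length is at most $\ell/\sigma$.
\item Its lifts have distance at least $\sigma\ell$ from all $\psi_{i'}(N)$ and from all $\mathcal P_{\tau'}$, $\tau'\ne\tau$.
\item Between $I_\tau$ and $I'_\tau$ its lifts have width at least $\sigma\ell$, and it has distance at least $\sigma\ell$ from the host's disc and from $T\cup J$.
\end{itemize}
The last assertion about $T\cup J$ follows from (b) if $i$ is new. If $i$ is old, it holds because the lift in the host's sheet avoids the obstacle of $\tau$.

\medskip\noindent\emph{Step 5: general position.}
Replace the middle part of $\alpha_\tau$ by an inscribed polygonal path with very short edges, the number of edges being uniformly bounded. Only a uniformly bounded number of other tasks have lifts near those of $\alpha_\tau$. Enumerate the tasks and apply Lemma \ref{generic} to them in turn. As the unit of length we take a small uniform multiple of $\ell$, and as the given segments we take the edges of the earlier nearby paths.

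The properties of Step 4 persist, with a smaller $\sigma$. Each $\alpha_\tau$ is now an embedded polygonal arc with uniformly bounded geometry. The lifts of different arcs are uniformly separated. Indeed, the part of a later arc which is not covered by Lemma \ref{generic}(ii) has its lifts very close to its own protected set, and the other lifts avoid that set.

\medskip\noindent\emph{Step 6: pushing the branch set.}
Fix $\tau$. Let $\Delta$ be the host's disc, $z=\pt{-2}6$ and $\Pi=\{x_1=-2\}$. Prolong $\alpha_\tau$ slightly into $\Delta$ and slightly past $z$, and round its corners. Choose an orthonormal normal frame along it whose first vector is perpendicular to $\Delta$ on the initial segment and to $\Pi$ on the final one. This gives coordinates $(t,\xi_1,\dots,\xi_{n-1})$ on a thin open tube around the arc. By Step 5, the radius of the tube and these coordinates satisfy uniform bounds. Let $W$ be the union of the tube and $J$. If the tube is thin enough, it meets $\Delta$ and $J$ only along its two straight ends, and $W\cap T\subset J$.

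The two lifts extend to two disjoint sheets over $W\setminus\Delta$. We denote them by $s$ and $s'$, where over $J$ the sheet $s$ is the outer sheet of $i$ and $s'=s_{q',j}$. By Lemma \ref{bouquet}(iii), they form, together with the points over $W\cap\Delta$ in their closures, an open set $\widetilde W_\tau$ which $g_0$ maps properly onto $W$. For thin tubes the sets $\widetilde W_\tau$ are pairwise disjoint, and they miss all $\psi_{i'}(N)$ and all $\mathcal P_{\tau'}$ with $\tau'\ne\tau$.

Let $h_1$ be a diffeomorphism, compactly supported in the tube, which changes only the coordinate $t$ and moves a point of the arc in the relative interior $\Delta^\circ$ of $\Delta$ to $z$. It preserves $\{\xi_1=0\}$. Hence $h_1(\Delta\cap W)\cap J\subset\Pi$, and $h_1(\Delta^\circ\cap W)$ contains a neighbourhood of $z$ in $\Pi$. Let $h_2$ be a radial diffeomorphism about $z$, compactly supported in $J$, which expands this neighbourhood so that it covers $\Pi\cap B(z,\frac14)$. The map $h=h_2\circ h_1$ is uniformly bi-Lipschitz, and
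\begin{equation}\label{cross}
T\cap h(\Delta\cap W)=T\cap h(\Delta^\circ\cap W)=T\cap\Pi .
\end{equation}

Put $g_1=h\circ g_0$ on $\widetilde W_\tau$, for all tasks simultaneously, and $g_1=g_0$ elsewhere. By properness each modification has compact support, so $g_1$ is tame. Define a map $s_\tau$ on $T\setminus\Pi$ as follows:
\begin{itemize}
\item where $x_1<-2$, it is $s\circ h^{-1}$ in $J$ and the outer sheet of $i$ outside $J$;
\item where $x_1>-2$, it is $s'\circ h^{-1}$ in $J$ and $s_{q',j}$ outside $J$.
\end{itemize}
The sheets $s$ and $s'$ are interchanged across $\Delta^\circ$. So \eqref{cross} shows that $s_\tau$ extends continuously across $\Pi$ to a sheet of $g_1$ over all of $T$.

\medskip\noindent\emph{Step 7: conclusion.}
The sets $s_\tau(T)\subset\mathcal P_\tau\cup\widetilde W_\tau$ are pairwise disjoint. The set $s_\tau(T)$ meets $\bigcup_{i'}\psi_{i'}(N)$ exactly in the points of $\psi_i(N)$ which lie in the outer sheet over $T_1$. Put $g=\Theta\circ g_1$ on $s_\tau(T)$, in the coordinates of $\tau$, and $g=g_1$ elsewhere. Then (i) holds by the definition of $G_\lambda$.

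We have modified the map three times, each time on a locally finite family of disjoint sets and with uniform bounds. So $g$ is tame and satisfies (ii). Each modification moves the value at $x$ by $O(\delta(x))$, and all new values lie in the balls $B(y_q,1.1\rho_q)$. This gives (iii).
\end{proof}

\section{A fold which is covered at all scales}\label{iter}

In this section we apply Proposition \ref{link} to $G_\lambda$ itself and iterate. We first need sites, and room for the new copies.

Let $G$ be an $L$-tame, orientation-preserving local diffeomorphism of $\Omega$, and put $\rho(x)=\delta(x)/(100L)$. For a small $\beta=\beta(L)$, choose a maximal set $X\subset\Omega$ such that the balls $B(x,\beta\delta(x))$, $x\in X$, are disjoint. We call the pairs $(x,\rho(x))$, $x\in X$, \emph{inner sites}. By maximality, for every $z\in\Omega$ there is an inner site $q$ with
\begin{equation}\label{net}
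|x_q-z|\le3\beta\delta(z),\qquad|y_q-G(z)|\le\rho(z)/100,\qquad|\rho_q-\rho(z)|\le\rho(z)/100 .
\end{equation}

\begin{lemma}\label{sites}
The inner sites form a $\kappa$-system for $G$, with $\kappa=\kappa(L)$. For $G=G_\lambda$ and $\Omega=\Omega_\lambda$ they can be extended to a $\kappa$-system without folds, with $\kappa$ independent of $\lambda$, such that:
\begin{enumerate}[(i)]
\item $\rho_q\le100\lambda$ and $B(y_q,1.1\rho_q)\subset G_\lambda(\Omega_\lambda)$ for all $q$;
\item if $|z|=1$ and $t$ is small, there is a site with $|x_q-z|\le2t$, $\rho_q\le200t$ and $\oB(G_\lambda(z),t)\subset B(y_q,\rho_q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition (S1) is clear. To verify (S2) at an inner site, lift $[y_q,y]$ starting from $x_q$, and let $z$ be the endpoint. Then $\rho(z)$ is within $2\%$ of $\rho_q$. Stop the lifted segment when its image is at distance $\rho(z)/2$ from $y$, and move to a nearby inner site by \eqref{net}.

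Now let $G=G_\lambda$, and write $d(x)=1-|\varphi(x)|$. For each $x\in X$ choose $x'$ with $|x'-x|=\beta\delta(x)/2$. If $d(x')\le\lambda$, we add the \emph{outer site} $(x',100d(x'))$. Condition (S1) persists. Properties (i) and (ii) follow from \eqref{nbhd}, from $w\ge\delta/L$, and from \eqref{net}. It remains to check (S2) at an outer site $q$.

If $d(x_q)\le\lambda/4$, move radially to depth $3d(x_q)$ and then to a nearby outer site $q'$. Here $\rho_{q'}\ge2.9\rho_q$ and $|y_q-y_{q'}|\in[\rho_q/100,\rho_q/30]$, which gives (S2).

If $d(x_q)>\lambda/4$, then $25\lambda<\rho_q\le100\lambda$. Take $u\in E_\lambda$ within $10\lambda$ of $y_q/|y_q|$. Choose the sign so that, in the coordinates $\sigma_{u,\pm}$, the point $y$ has $x_1\ge0$. In these coordinates $|y_q|\le11$ and $|y|\le121$, so $y\in Z$. Consider the polygonal path through
$$y_q,\quad\pt{-3}1,\quad\pt{-3}6,\quad\pt06,\quad y .$$
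Its first edge lifts by $\varphi^{-1}$, and the rest lies in $Z$ and lifts by \eqref{Theta}. The lift has length $O(\lambda)$, and $\delta$ is comparable to $\lambda$ on it. Let $z$ be its endpoint.

In these coordinates the first three edges lie within $18$ of $y_q$, while $|y-y_q|>25$ and the last edge has length at most $128$. Stop at distance $\rho(z)/2$ from $y$. By convexity of the distance from $y_q$, the path up to this point lies in $B(y_q,|y-y_q|-\rho(z)/40)$. Now move to a nearby inner site by \eqref{net}.
\end{proof}

The next lemma is proved by corrugation, in the manner of Kuiper \cite{Ku}.

\begin{lemma}\label{wrinkle}
For every $K$ there is a diffeomorphism $e$ of $\R^n$, compactly supported in $B(0,2)$, such that $|De(x)v|\ge K|v|$ for all $v$ and all $x$ in a neighbourhood of the unit sphere $S$.
\end{lemma}

\begin{proof}
Let $\iota:S\to B(0,2)$ be an embedding isotopic to the inclusion, with unit normal $\nu$. Suppose that its induced metric $\mathfrak g$ is at least $\frac9{10}$ of the round metric $\mathfrak g_0$. Let $u$ be a coordinate function on $S$. With gradient and exponential map taken in $\mathfrak g$, put
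$$\tau(x)=\exp_x\big(\tfrac\varepsilon4\sin(2u/\varepsilon)\nabla u\big),\qquad\iota'=\iota\circ\tau+\sqrt2\,\varepsilon\cos(u/\varepsilon)\,\nu\circ\tau .$$
Up to parallel transport, $D\tau=I+\frac12\cos(2u/\varepsilon)\nabla u\otimes du+O(\varepsilon)$. Since $|\nabla u|^2\le\frac{10}9$, for small $\varepsilon$ the map $\tau$ is a diffeomorphism isotopic to the identity. So $\iota'$ parametrizes a small normal graph over $\iota(S)$, and it is an embedding isotopic to $\iota$. Its metric is at least
$$\mathfrak g+\big(\cos(2u/\varepsilon)+2\sin^2(u/\varepsilon)\big)du^2-O(\varepsilon)\mathfrak g=\mathfrak g+du^2-O(\varepsilon)\mathfrak g .$$
We have $\sum_jdx_j^2=\mathfrak g_0$. Repeating this step with each coordinate sufficiently often, with total error less than $\mathfrak g_0/10$, we reach a metric at least $4K^2\mathfrak g_0$.

Extend the isotopy to an ambient isotopy supported in $B(0,2)$. Finally compose with a diffeomorphism which fixes the new hypersurface pointwise and stretches its normal direction by a sufficiently large factor.
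\end{proof}

\begin{theorem}\label{block}
For every sufficiently small $\lambda$ there are a constant $C$ and a Lipschitz map $F_\lambda:N\to\R^n$ such that $F_\lambda=G_\lambda$ outside $\Omega_\lambda$, $F_\lambda(N)=G_\lambda(N)$, and $F_\lambda$ is $C$-covering at every interior point of $N$. Every point of the unit sphere has infinitely many preimages under $F_\lambda$.
\end{theorem}

\begin{proof}
We will choose $e$ as in Lemma \ref{wrinkle}. Write
$$D=e(N),\qquad\Omega'=e(\Omega_\lambda),\qquad B'=e(\oB(0,1)),\qquad G'=G_\lambda\circ e^{-1}.$$
We will construct a continuous map $H:D\to\R^n$, points $y_i$, and homotheties $h_i(z)=x_i+r_iz$ with $r_i\le\frac12$, with the following properties.
\begin{enumerate}[(i)]
\item $H=G'$ outside $\Omega'$, and $H(\Omega')\subset G'(\Omega')$.
\item The sets $h_i(D)$ are disjoint and form a locally finite family in $\Omega'$, and $H\circ h_i=y_i+r_iG'$ on $D$.
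\item $H$ is tame on $\Omega'$, with positive Jacobian a.e.\ outside the sets $h_i(B')$.
\item For each $z\in\Omega'$ there is an $i$ with $h_i(D)\subset B(z,C\dist(z,\partial\Omega'))$ and $G'(z)\in B(y_i,r_i)$.
\item For each $z\in\partial B'$ and each small $t$ there is an $i$ with $h_i(D)\subset B(z,Ct)$ and $\oB(G'(z),t)\subset B(y_i,r_i)$.
\end{enumerate}

We first show how these properties give the theorem. Let $F_0=G'$. Define $F_{k+1}$ to be $y_i+r_iF_k\circ h_i^{-1}$ on $h_i(D)$, and $H$ elsewhere. By induction $F_k=G'$ outside $\Omega'$, and $F_k(\Omega')\subset G'(\Omega')$. Only finitely many $r_i$ exceed any given positive number, so each $F_k$ is continuous. The domain and the target are scaled by the same factor $r_i$. Hence, by the gluing principle, the $F_k$ are locally Lipschitz in $\inter D$ with a constant independent of $k$.

Since $r_i\le\frac12$, the $F_k$ converge uniformly. Their limit $F$ satisfies
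\begin{equation}\label{fix}
F\circ h_i=y_i+r_iF\ \text{ on }D,\qquad F=H\ \text{ outside }\bigcup_ih_i(D),\qquad F(\Omega')\subset G'(\Omega').
\end{equation}
In particular $F(h_i(B'))=\oB(y_i,r_i)$. So (iv) gives $F(D)=G'(D)$, and (v) gives the assertion about infinitely many preimages.

Put $D_0=B'\cup\overline{\Omega'}$, a compact subset of $\inter D$. The set $G'(\inter D)$ is open by \eqref{nbhd}, and it contains the compact set $F(D_0)$. Hence there is a $c>0$ with
\begin{equation}\label{margin}
\oB(F(z),c)\subset F(D)\qquad\text{for all }z\in D_0 .
\end{equation}

Now let $z\in\inter D$. Suppose first that for every $k$ the point $z$ lies in some set $h_{i_1}\circ\dots\circ h_{i_k}(D_0)$. By \eqref{fix} and \eqref{margin}, $F(\oB(z,4r))\supset\oB(F(z),cr)$ for $r=r_{i_1}\cdots r_{i_k}$. So $F$ is $4/c$-covering at $z$.

Otherwise, applying \eqref{fix} finitely many times, we may assume that $z$ lies in no $h_i(D_0)$. There are four cases.
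\begin{itemize}
\item If $z\in\Omega'$, then $F=H$ near $z$, and we use (iii) and \eqref{MV}.
\item If $z\notin\overline{\Omega'}$, then $F=G'$ near $z$, and we use \eqref{MV}.
\item If $z\in\partial B'$, we use (v).
\item If $z$ is on the outer boundary of $\Omega'$, then $G'$ is a diffeomorphism near $z$. Each $y$ near $F(z)$ equals $G'(z')$ for some $z'$ with $|z'-z|=O(|y-F(z)|)$. If $z'\notin\Omega'$, then $F(z')=y$. If $z'\in\Omega'$, then (iv) gives a preimage of $y$ under $F$ within $C|z'-z|$ of $z'$.
\end{itemize}
In all cases $F$ is covering at $z$, with a constant independent of $z$. Thus $F_\lambda=F\circ e$ has the required properties.

It remains to carry out the construction. The constants $L$ and $\kappa$ of the system in Lemma \ref{sites} do not depend on $\lambda$. So neither does the map $\Phi$ given by Proposition \ref{link}. Take $e$ from Lemma \ref{wrinkle} with $K=2L/\min_ja_j$. Only now choose $\lambda$, so small that $\lambda<\min\{\lambda_0,1/300\}$ and that $e$ expands by $K$ on $\Omega_\lambda$. Let $g$, $\psi_i$, $y_i$ and $r_i$ be given by Proposition \ref{link}. Put $\chi_i=e\circ\psi_i$ and $x_i=\chi_i(0)$.

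By the choice of $K$, we have $|D\chi_i\,v|\ge r_i|v|$ on $B(0,3)$. Hence $\chi_i(B(0,3))\supset B(x_i,3r_i)$, and $\beta_i=\chi_i^{-1}\circ h_i$ is a $1$-Lipschitz, orientation-preserving embedding of $B(0,3)$ fixing $0$. The derivatives of $\chi_i/r_i$ of each positive order are bounded independently of $i$. So the restrictions of the $\beta_i$ to $\oB(0,\frac52)$ lie in a $C^1$-compact family of smooth orientation-preserving embeddings into $B(0,3)$.

By the disc theorem and isotopy extension \cite[Chapter 8]{Hi}, each member of this family extends to a compactly supported diffeomorphism of $B(0,3)$. By a cut-off, the restrictions to $\oB(0,2)$ of all $C^1$-close members extend with comparable bi-Lipschitz constants. Compactness therefore gives compactly supported diffeomorphisms $\bar\beta_i$ of $B(0,3)$, bi-Lipschitz with a common constant, which agree with $\beta_i$ on $\oB(0,2)$. Define
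$$H=\begin{cases}g\circ\psi_i\circ e^{-1}\circ\bar\beta_i^{-1}\circ\chi_i^{-1}&\text{on }\chi_i(B(0,3)),\\ g\circ e^{-1}&\text{on the rest of }\Omega',\\ G'&\text{outside }\Omega'.\end{cases}$$
For $z\in D\subset B(0,2)$ we have $h_i(z)=\chi_i(\bar\beta_i(z))$, so
$$H(h_i(z))=g(\psi_i(e^{-1}(z)))=y_i+r_iG'(z).$$
This gives (ii). Continuity, (i) and (iii) follow from Proposition \ref{link} and Lemma \ref{sites}(i). Since $B(y_i,r_i)\supset B(y_q,\rho_q)$ for $i=(q,j)$, property (iv) follows from \eqref{net}, and (v) follows from Lemma \ref{sites}(ii).
\end{proof}

\begin{corollary}\label{complete}
Suppose that a tame map $G:\Omega\to\R^n$ has a $\kappa$-system. Then there are a constant $C$ and a locally $C$-Lipschitz map $f:\Omega\to\R^n$, which is $C$-covering at every point, such that $|f-G|\le C\delta$ and
\begin{equation}\label{witness}
B(y_q,\rho_q)\subset f(\Omega\cap B(x_q,C\rho_q))\qquad\text{for every site }q .
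\end{equation}
\end{corollary}

\begin{proof}
Take $\lambda$ small enough for both Proposition \ref{link} and Theorem \ref{block}. Put $f=y_i+r_iF_\lambda\circ\psi_i^{-1}$ on $\psi_i(N)$, and $f=g$ elsewhere. The maps $\psi_i/r_i$ are bi-Lipschitz with a common constant, so Theorem \ref{block} applies at the points of $\psi_i(\inter N)$. Near every other point $f=g$, and \eqref{MV} applies. The negative ball of the fold $(q,1)$ gives \eqref{witness}.
\end{proof}

\section{Sets with John complement lie in fibres}\label{secmain}

We can now prove our main result.

\begin{theorem}\label{main}
Let $n\ge3$ and $1\le m\le n$, and let $A\subset\R^n$ be non-empty. There is a Lipschitz quotient $\R^n\to\R^m$ which is constant on $A$ if and only if $A$ has John complement.
\end{theorem}

\begin{proof}
Necessity is Theorem \ref{necessary}. For sufficiency we may assume that $A$ is closed, and that $m=n$, since we can compose with a projection. Let $\Omega=\R^n\setminus A$. We will construct a tame map $G$ on $\Omega$ with $|G|\le C\delta$ which has a $\kappa$-system. The construction is a variant of Alexander's construction of branched covers \cite{Al}.

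Subdividing the Whitney cubes of $\Omega$, we obtain a locally finite triangulation whose simplices have diameter comparable to $\delta$. Up to translations and dilations by powers of $2$, it has only finitely many simplices. Colour the vertices with finitely many colours, so that the vertices of each simplex have different colours. Assign to the colours points $b_1,b_2,\dots$ of $\R^n$ with algebraically independent coordinates. If $v$ is a vertex of colour $l$ and $2^k\le\delta(v)<2^{k+1}$, put $G_0(v)=2^kb_l$. Extend $G_0$ affinely to the simplices. It is non-degenerate on each $n$-simplex. Its restrictions to the $n$-simplices are of finitely many \emph{types}, up to translations of the domain and simultaneous dilations of domain and target. The choices below are made once for each type.

On the simplices where $G_0$ preserves orientation, put $G=G_0$. Suppose that $G_0$ reverses orientation on $S$. Let $b$ be the barycentre of $G_0(S)$, and write the boundary of $G_0(S)$ as $\{b+R(\xi)\xi:|\xi|=1\}$. Choose $0<t_0<\min R$ and $r>3\max R$. Define $\iota(b+t\xi)=b+\mu(t,\xi)\xi$, where
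$$\mu(t,\xi)=r\min\{3t/t_0,\ t_0/(3t)\}\qquad\text{for }0<t\le t_0,$$
and where $\mu$ decreases affinely from $r/3$ to $R(\xi)$ on $[t_0,R(\xi)]$. Put $G=\iota\circ G_0$ on $S$. Then $G=G_0$ on $\partial S$, and $x\mapsto(G_0|_S)^{-1}(b+t_0\bar x/3)$ is a fold of $G$ with centre $b$ and radius $r$.

The map $G$ is tame, $|G|\le C\delta$, and the Jacobian is positive a.e.\ outside the negative balls. Outside these balls and the $(n-2)$-skeleton, $G$ is a local homeomorphism. Indeed, near an interior point of a facet, the two adjacent simplices are mapped with the same orientation, and hence to opposite sides of the image of the facet.

In each $n$-simplex $q$ choose an interior point $x_q$ with $y_q=G(x_q)\ne0$, outside the closure of the image of the fold if there is one. Write $\delta_q=\delta(x_q)$. As there are only finitely many types, $|y_q|$ is comparable to $\delta_q$. Within $q$ we can join $x_q$ to the centres of the facets, and to the points of depth $r/2$ of the outer sheet, by paths of length $O(\delta_q)$ and width at least a constant times $\delta_q$.

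Let $\gamma$ be the curve of Definition \ref{john} which starts at $x_q$. It satisfies
$$\delta(\gamma(t))\ge\max\{ct,\delta_q-t\}\ge c\delta_q/2 .$$
Let $q'$ be an $n$-simplex containing $\gamma(C_1\delta_q)$. If the constant $C_1$ is large, then
\begin{equation}\label{far}
\delta_{q'}\ge2\delta_q,\qquad|y_{q'}|\ge2\max_{x\in q}|G(x)| .
\end{equation}
The simplices which meet $\gamma([0,C_1\delta_q])$ are bounded in number, have size comparable to $\delta_q$, and are connected through facets. So $x_q$ is joined to $x_{q'}$ by a path of length $O(\delta_q)$ and width at least a constant times $\delta_q$. On this path, and on $q$, we have $|G|\le C_2\delta_q$. Put $\rho_q=20C_2\delta_q$.

For small $\kappa$, these sites and the folds of $G$ form a $\kappa$-system. Condition (S1) is clear. In (S2) we use $q'$ and the path just found. Its image lies in $\oB(y_q,\rho_q/10)$, and by \eqref{far}
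$$0.9\rho_q\le|y-y_{q'}|\le1.2\rho_q\le0.9\rho_{q'},\qquad|y_q-y_{q'}|\ge|y_q| .$$
In (S3), for a fold in the simplex $q$, we use the same $q'$. We run the path backwards and continue it inside $q$. The ball bounded by the crease lies in $G(q)$, so \eqref{far} gives the required inclusion.

Let $f$ be given by Corollary \ref{complete}, and put $f=0$ on $A$. Since $|f|\le C\delta$, the map $f$ is continuous, and it is Lipschitz by the gluing principle. It is covering, with a fixed constant, at all points of $\Omega$.

Let $x\in A$ and $t>0$. By Definition \ref{john}, there is a simplex $q$ within distance $t$ of $x$ with $\rho_q$ comparable to $t$. As $|y_q|\le\rho_q/20$, the inclusion \eqref{witness} shows that $f(B(x,C't))\supset\oB(0,\rho_q/2)$ for a constant $C'$. So $f$ is also covering, with a fixed constant, at all points of $A$. By Lemma \ref{global}, $f$ is a Lipschitz quotient.
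\end{proof}

Combining this with Remark \ref{examples}, we obtain the following.

\begin{corollary}
For every $n\ge3$ there is a Lipschitz quotient $\R^n\to\R^n$ which is constant on a hyperplane. The supremum of the Hausdorff dimensions of fibres of Lipschitz quotients $\R^n\to\R^n$ is $n$, and it is not attained.
\end{corollary}

\section{An example which is the identity outside a ball}\label{compact}

The maps of Section \ref{secmain} are complicated on all of $\R^n$. Discreteness can also be destroyed by a local change of the identity.

\begin{theorem}
For every $n\ge3$ there is a Lipschitz quotient $f:\R^n\to\R^n$ which is the identity outside $B(0,1)$, which is an orientation-reversing similarity on some ball, and whose fibres over all the points of some sphere are infinite.
\end{theorem}

\begin{proof}
Let $G$ be the identity on $\Omega=B(0,1)$. By Lemma \ref{sites}, its inner sites form a $\kappa$-system. Take $f$ from Corollary \ref{complete} and extend it by the identity. It is Lipschitz by the gluing principle.

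By \eqref{net} and \eqref{witness}, each $y\in\Omega$ has a preimage within $O(\delta(y))$ of $y$. Hence $f$ is covering, with a fixed constant, at the points of $\partial\Omega$ as well. By Lemma \ref{global}, $f$ is a Lipschitz quotient.

For every $i$, the map $\psi_i$ is a homothety and $f\circ\psi_i=y_i+r_iF_\lambda$ on $N$. Since $F_\lambda(x)=\bar x$ on $B(0,1)$, the remaining assertions follow from Theorem \ref{block}.
\end{proof}

\section{Open problems}

We close with three questions suggested by these results.
\begin{itemize}
\item Theorem \ref{main} characterizes the subsets of fibres, and the fibre which we construct is larger than $A$. Is every closed set with John complement equal to a fibre of a Lipschitz quotient $\R^n\to\R^n$?
\item We have made no attempt to keep the constants small. What is the infimum of the numbers $L$ for which some non-discrete map $\R^n\to\R^n$ satisfies \eqref{LQ}?
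\item Is a Lipschitz quotient $\R^n\to\R^n$ with countable fibres necessarily discrete?
\end{itemize}

\end{document}
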